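\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bmo}{{B\!M\!O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The $T(1)$ theorem without geometric doubling]
{The $T(1)$ theorem on arbitrary metric spaces and Carleson measures for complete Pick spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\mu$ be a measure on a metric space with $\mu(B(x,r))\leq r^n$ or, more generally, an upper doubling measure. We prove the $T(1)$ theorem for $\mu$ with no hypothesis on the space, for kernels with Dini regularity. In particular, in $\R^d$ the constants do not depend on $d$. The main tool is a Littlewood-Paley decomposition, built from a random walk, which exists on every metric measure space. As an application, we characterize the Carleson measures of the Drury-Arveson space in infinitely many variables, and of every complete Pick space, by one testing condition with absolute constants. A geometric description of the interpolating sequences of these spaces follows.
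\end{abstract}

\maketitle

\section{Introduction}

Since the works \cite{NTV1}, \cite{NTV2}, \cite{Tolsa1}, \cite{Tolsa2}, \cite{NTV3}, it is understood that Calder\'on-Zygmund theory does not need a doubling measure. However, a second doubling hypothesis has remained in the $L^2$ theory, and this one concerns the space. A metric space is \emph{geometrically doubling} if every ball can be covered by a bounded number of balls of half its radius. The weak type estimates of \cite{NTV2} hold on any separable metric space. By contrast, the non doubling versions of the $T(1)$ theorem of David and Journ\'e \cite{DJ} use dyadic cubes or Besicovitch's covering theorem. They have been proved in $\R^d$, with constants that depend on $d$, and on geometrically doubling spaces \cite{HM}, \cite{VW}. Without geometric assumptions, Gatto \cite{Gatto} and Bramanti \cite{Bramanti} obtained $L^2$ bounds from estimates in H\"older spaces, but their conditions on $T(1)$ are far from being necessary.

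This paper has two goals. The first is to prove the $T(1)$ theorem with no assumption on the space. The second is to apply it to a problem in which the natural metric space is not geometrically doubling, namely the description of Carleson measures for complete Pick spaces.

We begin with some definitions. Throughout, $(X,d)$ is a metric space and $\mu$ is a $\sigma$-finite measure on a $\sigma$-algebra for which $d$ is jointly measurable. Balls are open, and $\rho B$ has the same center as $B$ and $\rho$ times its radius. Following \cite{Hy}, we say that $\mu$ is \emph{upper doubling} if there are a constant $C_0$ and a positive measurable function $\lambda(x,r)$, non decreasing in $r$, such that
\begin{equation}\label{upper}
\begin{gathered}
\mu(B(x,r))\leq\lambda(x,r),\qquad \lambda(x,2r)\leq C_0\lambda(x,r),\\
\lambda(x,r)\leq C_0\lambda(y,r)\quad\text{if } d(x,y)\leq r.
\end{gathered}
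\end{equation}
The basic example is $\lambda(x,r)=r^n$, with $C_0=2^n$.

\begin{definition}\label{defcz}
A measurable function $K(x,y)$, defined for $x\neq y$, is a \emph{Calder\'on-Zygmund kernel with constant $A$} if
\begin{itemize}
\item[(1)] $|K(x,y)|\leq A/\lambda(x,d(x,y))$,
\item[(2)] for some non decreasing $\omega\geq0$ with $\int_0^1\omega(t)\,dt/t\leq1$,
$$|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\leq \frac{A}{\lambda(x,d(x,y))}\,\omega\Bigl(\frac{d(x,x')}{d(x,y)}\Bigr)$$
whenever $d(x,x')\leq d(x,y)/2$.
\end{itemize}
\end{definition}

For $\ve>0$ we let $T_\ve$ be the integral operator with kernel $K_\ve=K\chi_{\{d>\ve\}}$, and $T_\ve^*$ its transpose for the pairing $\langle f,g\rangle=\int fg\,d\mu$. A function $h$ is in $\bmo_\rho(\mu)$ with norm at most $A$ if $\int_B|h-m_Bh|\,d\mu\leq A\mu(\rho B)$ for all balls $B$, where $m_Bh$ is the mean of $h$ on $B$. The function $T_\ve1$ is defined modulo constants in the usual way (see Section \ref{seckernel}).

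\begin{theorem}\label{t1}
Let $\mu$ be an upper doubling measure on an arbitrary metric space, let $K$ be a Calder\'on-Zygmund kernel with constant $A$, and let $\rho\geq4$. Assume that one of the following conditions holds for all balls $B$ and all $\ve>0$:
\begin{itemize}
\item[(a)] $\int_B|T_\ve\chi_B|\,d\mu+\int_B|T^*_\ve\chi_B|\,d\mu\leq A\mu(\rho B)$;
\item[(b)] $|\langle T_\ve\chi_B,\chi_B\rangle|\leq A\mu(\rho B)$, and $T_\ve1$, $T_\ve^*1$ belong to $\bmo_\rho(\mu)$ with norm at most $A$.
\end{itemize}
Then $\|T_\ve\|_{L^2(\mu)\to L^2(\mu)}\leq CA$ for all $\ve>0$, where $C$ depends only on $C_0$ and $\rho$. Conversely, if the operators $T_\ve$ are uniformly bounded on $L^2(\mu)$, then both conditions hold for some $A$.
\end{theorem}

Let us comment on the statement. It applies, for instance, to any measure with $\mu(B(x,r))\leq r^n$ in a Hilbert or Banach space. In $\R^d$ it gives a bound independent of $d$. Regarding the regularity of the kernel, Grau de la Herr\'an and Hyt\"onen \cite{GH} proved the non doubling theorem in $\R^d$ under the stronger condition $\int_0^1\omega(t)(1+\log\frac1t)^{1/2}\,dt/t<\infty$, and Li \cite{Li} recently reached the Dini condition in the classical Euclidean setting. We do not treat kernels which satisfy only H\"ormander's integral condition, nor the $T(b)$ theorem.

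We turn to the application. Let $\HH$ be a separable Hilbert space of functions on a set $\Omega$, with a normalized irreducible complete Pick kernel $k$. By a theorem of Agler and McCarthy \cite{AM}, this means that
\begin{equation}\label{pick}
k(x,y)=\frac1{1-(\beta(x),\beta(y))},
\end{equation}
where $\beta$ is an injection of $\Omega$ into the open unit ball of $\ell^2$ whose range contains $0$, and $(\cdot,\cdot)$ is the inner product of $\ell^2$. The class contains the Hardy and Dirichlet spaces of the disc and the Drury-Arveson spaces $H^2_d$, $1\leq d\leq\infty$, for which $\beta$ is the identity. Let $\mu$ be a finite measure on $\Omega$ for which $\beta$ is measurable. Its \emph{Carleson constant} $\|\mu\|_{\mathcal C}$ is the best constant in $\int|f|^2d\mu\leq\|\mu\|_{\mathcal C}\|f\|_\HH^2$.

For $d<\infty$, the Carleson measures of $H^2_d$ were described by Arcozzi, Rochberg and Sawyer \cite{ARS} through conditions on a tree, and by Tchoundja \cite{Tch} and Volberg and Wick \cite{VW} through non doubling $T(1)$ theorems. In these works the constants depend on $d$, so they do not reach $H^2_\infty$ or a general kernel \eqref{pick}. We define the \emph{boxes} of $k$ by
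$$Q(x,r)=\{y\in\Omega:\,|k(x,y)|>1/r\},\qquad x\in\Omega,\ r>0.$$
Since $\re k>0$, the following quantity makes sense:
$$[\mu]=\sup_Q\frac1{\mu(Q)}\int_Q\int_Q\re k(y,z)\,d\mu(y)\,d\mu(z),$$
the supremum being over the boxes of positive measure.

\begin{theorem}\label{carleson}
There is an absolute constant $C$ such that, for every kernel \eqref{pick} and every finite measure $\mu$,
$$[\mu]\leq\|\mu\|_{\mathcal C}\leq C\,[\mu].$$
\end{theorem}

Aleman, Hartz, McCarthy and Richter \cite{AHMR} proved that a sequence $\{x_i\}$ is interpolating for the multiplier algebra of $\HH$ if and only if it is weakly separated and $\sum_ik(x_i,x_i)^{-1}\delta_{x_i}$ is a Carleson measure. Weak separation means that $|k(x_i,x_j)|^2\leq c\,k(x_i,x_i)k(x_j,x_j)$ for some $c<1$ and all $i\neq j$. Together with Theorem \ref{carleson}, this gives a criterion which involves only the values of the kernel.

\begin{coro}
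Set $w_i=1/k(x_i,x_i)$. The sequence $\{x_i\}$ is interpolating for the multiplier algebra of $\HH$ if and only if it is weakly separated, $\sum_iw_i<\infty$, and for some $C$ and all boxes $Q$,
$$\sum_{x_i,x_j\in Q}w_iw_j\re k(x_i,x_j)\leq C\sum_{x_i\in Q}w_i.$$
\end{coro}

As in \cite{DJS} and \cite{Tolsa2}, our proof of Theorem \ref{t1} rests on an approximation of the identity, and the main difficulty is to construct it. Our building block is the step $M_k$ of a lazy random walk which jumps a distance at most $100^{-k}$. Operators with such a Dirac component already appear in \cite{Tolsa2}. A single step has no smoothing effect where $\mu$ has low density. The new point is that the recursion
$$S_k=S_{k+1}^2\,M_k\,S_{k+1}^2$$
produces operators which are local and which smooth at all finer scales, in an $L^2$ sense and with absolute constants. They also define a martingale, in the spirit of Rota \cite{Rota} and Stein \cite{Stein}, and this martingale takes the place of the dyadic cubes. To reach the Dini condition we group scales in blocks of length $2^m$, a device used for rough singular integrals in \cite{HRT}.

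The paper is organized as follows. The operators $S_k$ are constructed in Section \ref{secapprox}, and Section \ref{seclp} contains the Littlewood-Paley estimates. These two sections do not use \eqref{upper}. In Section \ref{seckernel} we decompose the kernel and transfer the testing conditions to the random walk. In Section \ref{secred} we reduce Theorem \ref{t1} to the boundedness of a paraproduct, which is shown in Section \ref{secpara}. Theorem \ref{carleson} is proved in Section \ref{secpick}.

We write $a\lesssim b$ if $a\leq Cb$, where $C$ depends at most on $C_0$ and $\rho$. In Sections \ref{secapprox} and \ref{seclp} the constant is absolute, or depends only on $p$ in $L^p$ estimates. The norm of $L^2(\mu)$ is denoted by $\|\cdot\|$.

\section{The approximation of the identity}\label{secapprox}

Set $r_k=100^{-k}$ and fix integers $k_0\leq k_1$. No estimate will depend on $k_0$ or $k_1$. For $k_0\leq k\leq k_1$, let $J_k\geq0$ be a symmetric measurable function on $X\times X$ such that
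\begin{equation}\label{jump}
J_k(x,y)=0\ \text{ if } d(x,y)\geq r_k,\qquad \theta_k(x):=\int J_k(x,y)\,d\mu(y)\leq\frac12.
\end{equation}
On any space whose balls have finite positive measure one can take
$$J_k(x,y)=\frac{\chi_{\{d(x,y)<r_k\}}}{2\max\{\mu(B(x,r_k)),\mu(B(y,r_k))\}}.$$
We denote
\begin{align*}
\EE_k(h)&=\iint J_k(x,y)\,|h(x)-h(y)|^2\,d\mu(x)\,d\mu(y),\\
M_kh(x)&=(1-\theta_k(x))\,h(x)+\int J_k(x,y)\,h(y)\,d\mu(y).
\end{align*}
The operator $M_k$ is given by a Markov kernel and is self-adjoint on $L^2(\mu)$. Since $\langle(I-M_k)h,\bar h\rangle=\frac12\EE_k(h)\leq\|h\|^2$, we have $0\leq M_k\leq I$.

\begin{definition}
We set $S_k=I$ for $k>k_1$ and, for $k_0\leq k\leq k_1$,
$$U_k=S_{k+1}^2M_kS_{k+1},\qquad S_k=U_kS_{k+1}=S_{k+1}^2M_kS_{k+1}^2.$$
Also, $P_k=S_k^2$ and $D_k=P_{k+1}-P_k$.
\end{definition}

By induction, $S_k$ is a self-adjoint Markov operator with $0\leq S_k\leq I$. It is a product of steps $M_j$, $j\geq k$. If $R_k$ is the sum of the numbers $r_j$ over all these factors, then $R_k=r_k+4R_{k+1}$, and so
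\begin{equation}\label{range}
R_k\leq\tfrac{25}{24}\,r_k.
\end{equation}
The measure $S_k(x,\cdot)$ is concentrated on the points at distance at most $R_k$ from $x$.

For a contraction $U$ of $L^2(\mu)$ we write $|h|_U=(\|h\|^2-\|Uh\|^2)^{1/2}$. This is a seminorm, since it equals $\|(I-U^*U)^{1/2}h\|$. It satisfies $|h|_U\leq\|h\|$ and
\begin{equation}\label{chain}
|h|_{UV}^2=|h|_V^2+|Vh|_U^2.
\end{equation}
If $0\leq U\leq I$, the spectral theorem gives
\begin{equation}\label{spec}
\|h-Uh\|^2\leq\langle(I-U)h,\bar h\rangle\leq|h|_U^2,\qquad |Uh|_U\leq|h|_U.
\end{equation}
We put
$$d_k(f)=|S_{k+1}f|_{U_k}=\bigl(\|S_{k+1}f\|^2-\|S_kf\|^2\bigr)^{1/2},$$
and $d_k(f)=0$ for $k>k_1$. Thus $\sum_kd_k(f)^2\leq\|f\|^2$. The next lemma is the smoothing property mentioned in the Introduction.

\begin{lemma}\label{smooth}
For $k_0\leq k\leq j\leq k_1$,
\begin{equation}\label{sm}
|P_kf|_{S_j}+\EE_j(P_kf)^{1/2}\lesssim2^{-(j-k)/2}\,d_k(f).
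\end{equation}
Moreover, $\|P_kf-S_kf\|\lesssim d_k(f)$.
\end{lemma}

\begin{proof}
Write $S=S_{k+1}$. Given $h$, set $w=M_kS^2h$, so that $S_kh=S(Sw)$. By \eqref{chain}, $|w|_S^2+|Sw|_S^2\leq|h|_{S_k}^2$, and by \eqref{spec}, $|Sw|_S\leq|w|_S$. Hence $S_kh=S_{k+1}h'$ for a function $h'$ with $|h'|_{S_{k+1}}\leq2^{-1/2}|h|_{S_k}$. Iterating, we get $S_kh=S_jh''$ with $|h''|_{S_j}\leq2^{-(j-k)/2}|h|_{S_k}$. Then \eqref{spec} yields
\begin{equation}\label{sm1}
|S_kh|_{S_j}\leq2^{-(j-k)/2}|h|_{S_k}.
\end{equation}

Now let $h=Sf$ and $d_k=d_k(f)=|h|_{U_k}$. As $U_k=SSM_kS$ is a product of four positive contractions, \eqref{chain} and \eqref{spec} give
$$\|h-Sh\|\leq|h|_S\leq d_k,\qquad\|h-U_kh\|\leq2d_k.$$
Therefore $|Sh|_{U_k}\leq2d_k$ and $|h|_{S_k}^2=|h|_S^2+|Sh|_{U_k}^2\leq5d_k^2$. Since $S_kf=U_kh$, we obtain
\begin{equation}\label{sm2}
|S_kf|_{S_k}\leq|h|_{S_k}+2d_k\leq5d_k.
\end{equation}
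By \eqref{spec}, this proves the last assertion. Applying \eqref{sm1} to $S_kf$, we get the bound for $|P_kf|_{S_j}$.

Finally, for any $h$ we have $\EE_j(h)\leq2|h|_{M_j}^2$ and
$$|h|_{M_j}\leq|S_{j+1}^2h|_{M_j}+\|h-S_{j+1}^2h\|\leq2|h|_{S_j},$$
again by \eqref{chain} and \eqref{spec}. This gives the bound for $\EE_j(P_kf)$.
\end{proof}

\section{Littlewood-Paley type estimates}\label{seclp}

Consider the random walk $X_{k_0},\dots,X_{k_1+1}$ whose transition from $X_k$ to $X_{k+1}$ is given by $U_k$. We write $X_\infty=X_k=X_{k_1+1}$ for $k>k_1$. Let $\PP_x$ be the law of the walk started at $x$, let $\PP=\int\PP_x\,d\mu(x)$, and let $\E$ be the integral with respect to $\PP$. Under $\PP$, each $X_k$ has law $\mu$. Given the past $\FF_k$ up to $X_k$, the law of $X_\infty$ is $S_k(X_k,\cdot)$. In particular,
\begin{equation}\label{dist}
d(X_k,X_\infty)\leq2r_k.
\end{equation}
For $f\in L^2(\mu)$, the sequence
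$$f_k=S_kf(X_k)=\E[f(X_\infty)\,|\,\FF_k]$$
is a martingale with last term $f_\infty=f(X_\infty)$. Its differences $\Delta_kf=f_{k+1}-f_k$ satisfy $\E|\Delta_kf|^2=d_k(f)^2$. Moreover,
\begin{equation}\label{dual}
\langle h,P_kf\rangle=\langle S_kh,S_kf\rangle=\E[h(X_\infty)f_k],
\end{equation}
that is, $P_kf(X_\infty)=\E[f_k\,|\,X_\infty]$. We denote by $\|\cdot\|_\PP$ the norm of $L^2(\PP)$, and we set
$$\osc_kh=\|h(X_\infty)-h(X_k)\|_\PP.$$

\begin{lemma}\label{walk}
Let $k_0\leq k\leq j$. Then:
\begin{itemize}
\item[(a)] $\|(P_j-P_k)g\|\leq\bigl(\sum_{k\leq i<j}d_i(g)^2\bigr)^{1/2}$;
\item[(b)] $|\langle h,(P_j-P_k)g\rangle|\leq(\osc_kh)\bigl(\sum_{k\leq i<j}d_i(g)^2\bigr)^{1/2}$;
\item[(c)] $\osc_j(P_kf)\lesssim2^{-(j-k)/2}d_k(f)$;
\item[(d)] $\|P_kf(X_j)-f_k\|_\PP\lesssim d_k(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{dual}, $\langle h,(P_j-P_k)g\rangle=\E[h(X_\infty)(g_j-g_k)]$, which gives (a). Since $g_j-g_k$ is orthogonal to $h(X_k)$, we also get (b). Next,
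$$(\osc_jh)^2=2\langle(I-S_j)h,\bar h\rangle\leq2|h|_{S_j}^2,$$
so (c) follows from \eqref{sm}. The left side of (d) is at most $\osc_j(P_kf)+\osc_k(P_kf)+\|P_kf-S_kf\|$, and we apply (c) and Lemma \ref{smooth}.
\end{proof}

We will use the inequalities of Doob and Burkholder and two further classical facts; see \cite{Garsia}. Let $W$ be a finite martingale starting at $0$, and let $s(W)=(\sum_k|W_{k+1}-W_k|^2)^{1/2}$. The first fact is Davis' inequality
\begin{equation}\label{davis}
\E|W_\infty|\lesssim\E\,s(W).
\end{equation}
The second combines the inequalities of John-Nirenberg and Fefferman. If $b$ is a bounded random variable and there are $\FF_k$-measurable variables $\gamma_k$ such that $\E[\,|b-\gamma_k|\;|\,\FF_{k+1}]\leq L$ for all $k$, then
\begin{equation}\label{feff}
|\E[bW_\infty]|\lesssim L\,\E\,s(W).
\end{equation}
All these inequalities hold with universal constants under each $\PP_x$. Integrating in $x$, they hold under $\PP$.

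The following theorem will not be needed later, but it shows that the operators $D_k$ give a Littlewood-Paley decomposition of $L^p(\mu)$ on every metric measure space.

\begin{theorem}\label{lp}
Set $D_{k_0-1}=P_{k_0}$. For $1<p<\infty$ and $f\in L^p(\mu)$,
$$C_p^{-1}\|f\|_{L^p(\mu)}\leq\biggl\|\Bigl(\sum_{k=k_0-1}^{k_1}|D_kf|^2\Bigr)^{1/2}\biggr\|_{L^p(\mu)}\leq C_p\|f\|_{L^p(\mu)},$$
where $C_p$ depends only on $p$.
\end{theorem}

\begin{proof}
We have $D_kf(X_\infty)=\E[\Delta_kf\,|\,X_\infty]$, with $\Delta_{k_0-1}f=f_{k_0}$. So the right inequality follows from those of Jensen and Burkholder.

For the left one we use Coifman's argument, as in \cite{DJS} and \cite{Tolsa2}. Write $I=\sum_mE_m$, where $E_m=\sum_kD_{k+m}D_k$. By the right inequality and duality, the operators $E_m$ are bounded on each $L^q(\mu)$, $1<q<\infty$, uniformly in $m$. For $m\geq1$, Lemma \ref{walk} gives
$$|\langle D_kf,D_{k+m}g\rangle|\lesssim2^{-m/2}\bigl(d_k(f)+d_{k+1}(f)\bigr)\,d_{k+m}(g),$$
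where $d_{k_0-1}=0$. Since $E_{-m}=E_m^*$, we get $\|E_m\|_{L^2\to L^2}\lesssim2^{-|m|/2}$ for $m\neq0$. By interpolation, there is $N=N(p)$ such that $\sum_{|m|>N}\|E_m\|_{L^p\to L^p}\leq1/2$. Then $\|f\|_{L^p(\mu)}\leq2\|\sum_{|m|\leq N}E_mf\|_{L^p(\mu)}$. We pair the last sum with $g\in L^{p'}(\mu)$ and apply the right inequality to $g$.
\end{proof}

\section{The kernel and the function $T(1)$}\label{seckernel}

We now start the proof of Theorem \ref{t1}. We may assume that $A=1$. By \eqref{upper}, the transpose of $K$ is also a Calder\'on-Zygmund kernel, so every estimate below has a counterpart for $T^*$. We will often use that
\begin{equation}\label{annulus}
\int_{s\leq d(x,y)\leq1000s}\bigl(|K(x,y)|+|K(y,x)|\bigr)\,d\mu(y)\lesssim1.
\end{equation}

Given $B=B(z,r)$, the function $T_\ve1$ is represented on $2B$ by
$$T_\ve\chi_{4B}(x)+\int_{X\setminus4B}\bigl(K_\ve(x,y)-K_\ve(z,y)\bigr)\,d\mu(y).$$
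By the Dini condition and \eqref{annulus}, the last integral is bounded on $2B$ by a constant. The converse assertion of Theorem \ref{t1} follows from this and the Cauchy-Schwarz inequality. For the direct assertion, we use the hypotheses only through the next lemma.

\begin{lemma}\label{test}
If (a) or (b) of Theorem \ref{t1} holds, then for every ball $B$,
$$\int_B|T_\ve\chi_{4B}|\,d\mu\lesssim\mu(4\rho B).$$
\end{lemma}

\begin{proof}
This is clear under (a). Assume (b), and let $B=B(z,r)$ and $B_s=B(z,s)$. The radii $s$ for which $x\in B_s$ and $y\notin B_s$ form a set of length at most $d(x,y)$. Hence
$$\frac1r\int_r^{2r}\!\int_{B_s}\int_{4B\setminus B_s}|K|\,d\mu\,d\mu\,ds\leq\int_{2B}\int_{4B}\frac{d(x,y)}r\,|K(x,y)|\,d\mu(y)\,d\mu(x)\lesssim\mu(2B).$$
So, by weak boundedness, there is $s\in[r,2r]$ with $|\int_{B_s}T_\ve\chi_{4B}\,d\mu|\lesssim\mu(2\rho B)$. By the $\bmo_\rho$ condition, $\int_{B_s}|T_\ve\chi_{4B}-m_{B_s}(T_\ve\chi_{4B})|\,d\mu\lesssim\mu(2\rho B)$. The lemma follows by adding both estimates.
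\end{proof}

Fix $\ve>0$ and two bounded functions $f,g$ which vanish outside some ball. Choose $k_1$ with $r_{k_1+1}<\ve\leq r_{k_1}$, and $k_0\leq k_1$ such that this ball has diameter less than $r_{k_0}/4$. From now on we apply the construction of Section \ref{secapprox} with
$$J_k(x,y)=\frac{\chi_{\{d(x,y)<r_k\}}}{2\max\{\lambda(x,r_k),\lambda(y,r_k)\}}.$$
Then \eqref{jump} holds, and
\begin{equation}\label{theta}
\theta_k(x)\gtrsim\mu(B(x,r_k))/\lambda(x,r_k).
\end{equation}

Let $\varphi$ be the continuous function which equals $1$ on $[0,\frac14]$, vanishes on $[\frac12,\infty)$, and is affine in between. For $k_0\leq j\leq k_1$, let $T_j$ be the operator with kernel
$$K_j(x,y)=K(x,y)\bigl[\varphi(d(x,y)/r_j)-\varphi(d(x,y)/r_{j+1})\bigr].$$
This kernel vanishes unless $r_j/400\leq d(x,y)\leq r_j/2$. On the ball that supports $f$ and $g$, the kernels of $T_\ve$ and $\sum_jT_j$ differ only where $r_{k_1+1}/4\leq d(x,y)\leq r_{k_1}$. By \eqref{annulus} and Schur's lemma, it is thus enough to prove that
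\begin{equation}\label{goal}
\Bigl|\sum_j\langle T_jf,g\rangle\Bigr|\lesssim\|f\|\,\|g\|.
\end{equation}
We denote
$$\tau_j=T_j1,\qquad b_k=\sum_{j=k}^{k_1}\tau_j,$$
with $b_{k_1+1}=0$. The corresponding functions for $T^*$ are $\tau_j^*$ and $b_k^*$. We also set $a_\ell=2^{-\ell}+\omega(2^{-\ell})$ for $\ell\geq1$, and $a_0=a_1$. This sequence is non increasing and $\sum_\ell a_\ell\lesssim1$.

\begin{lemma}\label{kernel}
If $d(x,x')\leq r_j/4$, then
\begin{equation}\label{k1}
|K_j(x,y)|\lesssim J_j(x',y).
\end{equation}
If $\ell\geq1$ and $d(x,x')\leq2r_{j+\ell}$, then
\begin{equation}\label{k2}
|K_j(x,y)-K_j(x',y)|\lesssim a_\ell\,J_j(x',y).
\end{equation}
\end{lemma}

\begin{proof}
If $K_j(x,y)\neq0$ and $d(x,x')\leq r_j/4$, then $d(x',y)<r_j$. By \eqref{upper}, the numbers $\lambda(x,d(x,y))$, $\lambda(x',r_j)$ and $\lambda(y,r_j)$ are then comparable. This gives \eqref{k1}, and also \eqref{k2} for $\ell=1$.

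Let $\ell\geq2$, and suppose that the left side of \eqref{k2} is not zero. Then $d(x,y)\geq r_j/800$ and $d(x',y)<r_j$. In particular $d(x,x')/d(x,y)\leq1600\cdot100^{-\ell}\leq2^{-\ell}$. Now \eqref{k2} follows from Definition \ref{defcz} and the Lipschitz continuity of $\varphi$.
\end{proof}

By \eqref{k1}, $|\tau_j|\lesssim1$, the operator $T_j$ is bounded on $L^2(\mu)$, and
\begin{equation}\label{low}
\|T_jh-\tau_jh\|\lesssim\EE_j(h)^{1/2}.
\end{equation}
By \eqref{k2} and \eqref{dist}, for all $\ell\geq0$ we have
\begin{equation}\label{high}
\osc_{j+\ell}(T_jh)\lesssim a_\ell\|h\|,\qquad|\tau_j(X_\infty)-\tau_j(X_{j+\ell})|\lesssim a_\ell.
\end{equation}
Here we have used that $X_{j+\ell}$ has law $\mu$. The case $\ell=0$ is trivial, since $a_0\geq1/2$.

The next lemma replaces the selection of doubling cubes in the usual proofs. The idea is to follow the walk until its first jump. Before that moment little kernel mass has been seen, and after it the walk is spread over a ball, so that the testing condition applies.

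\begin{lemma}\label{renewal}
For all $k$ and all $x\in X$, we have $S_k|b_k|(x)\lesssim1$.
\end{lemma}

\begin{proof}
Let $z\in X$ and $B=B(z,2r_j)$. For $x\in B$, the kernels which define $b_j(x)$ and $T_\ve\chi_{4B}(x)$ differ only where $r_j/4\leq d(x,y)\leq10r_j$ or $r_{k_1+1}/4\leq d(x,y)\leq r_{k_1}$. So \eqref{annulus} and Lemma \ref{test} yield
\begin{equation}\label{testb}
\int_{B(z,2r_j)}|b_j|\,d\mu\lesssim\mu(B(z,8\rho r_j)).
\end{equation}

We start the walk at $X_k=x$ and write $\E_x$ for the expectation, so that $S_k|b_k|(x)=\E_x|b_k(X_\infty)|$. The transition $U_j=S_{j+1}^2M_jS_{j+1}$ has three stages. First the walk moves by $S_{j+1}^2$ to a point $Z_j$. Then it \emph{jumps at level $j$} according to the measure $J_j(Z_j,y)\,d\mu(y)$, or else, with probability $1-\theta_j(Z_j)$, it stays at $Z_j$. Finally it moves by $S_{j+1}$ to $X_{j+1}$. By \eqref{range}, if there is no jump at level $j$, then all later positions are within distance $2R_{j+1}\leq r_j/4$ of $Z_j$.

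Let $\sigma$ be the first level $j\geq k$ with a jump, and $\sigma=k_1+1$ if there is none. Then
\begin{equation}\label{prob}
\sum_{j=k}^{k_1}\E_x\bigl[\chi_{\{\sigma\geq j\}}\theta_j(Z_j)\bigr]=\sum_{j=k}^{k_1}\PP_x(\sigma=j)\leq1.
\end{equation}
We split $b_k=\sum_{k\leq j<\sigma}\tau_j+b_\sigma$. For $j<\sigma$, \eqref{k1} gives $|\tau_j(X_\infty)|\lesssim\theta_j(Z_j)$. Thus the first part has bounded expectation, by \eqref{prob}.

For the second part, condition on the walk up to $Z_j=z$, with $\sigma\geq j$. The expectation of $\chi_{\{\sigma=j\}}|b_j(X_\infty)|$ is then
$$\int J_j(z,y)\,S_{j+1}^2|b_j|(y)\,d\mu(y)\leq\frac1{\lambda(z,r_j)}\int_{B(z,2r_j)}|b_j|\,d\mu\lesssim\frac{\mu(B(z,8\rho r_j))}{\lambda(z,r_j)}.$$
We have used that $S_{j+1}^2$ preserves $\mu$ and moves points by at most $r_j/4$, and then \eqref{testb}. The last quotient is always bounded.

Fix the least integer $m$ with $8\rho\,100^{-m}\leq1/2$. If $j\geq k+m$ and $\sigma\geq j$, there is no jump at level $j-m$, and so $B(Z_j,8\rho r_j)\subset B(Z_{j-m},r_{j-m})$. By \eqref{upper} and \eqref{theta}, the quotient is then at most a constant times $\theta_{j-m}(Z_{j-m})$. Therefore
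$$\E_x|b_\sigma(X_\infty)|\lesssim m+\sum_{j=k+m}^{k_1}\E_x\bigl[\chi_{\{\sigma\geq j-m\}}\theta_{j-m}(Z_{j-m})\bigr]\leq m+1.\qedhere$$
\end{proof}

Since $|\tau_i|\lesssim1$, we deduce that
\begin{equation}\label{cond}
\E\bigl[\,|b_k(X_\infty)|\;\big|\,\FF_j\bigr]\lesssim1+j-k\qquad\text{for }j\geq k.
\end{equation}
By \eqref{dual} and Jensen's inequality, $|D_kf(X_\infty)|^2\leq\E[\,|\Delta_kf|^2\,|\,X_\infty]$. As $\Delta_kf$ is $\FF_{k+1}$-measurable, \eqref{cond} gives the first of the estimates
\begin{equation}\label{weighted}
\int|b_{k+1}|\,|D_kf|^2\,d\mu\lesssim d_k(f)^2,\qquad\int|b_{k_0}|\,|P_{k_0}f|^2\,d\mu\lesssim\|f\|^2.
\end{equation}
The second one is obtained in the same way, with $f_{k_0}$ in place of $\Delta_kf$.

\section{Reduction to the paraproduct}\label{secred}

Let $Q_j=I-P_j$. We write
\begin{equation}\label{split}
\begin{split}
\langle T_jf,g\rangle={}&\langle T_jQ_jf,Q_jg\rangle+\langle T_jP_jf,P_jg\rangle\\
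&+\langle T_jP_jf,Q_jg\rangle+\langle T_j^*P_jg,Q_jf\rangle.
\end{split}
\end{equation}
In this section we estimate the first term and the cancellative part of the second one.

We group the scales finer than $j$ in blocks. For $m\geq0$, set $\ell_m=2^m-1$ and
\begin{gather*}
I_{j,m}=\{k:\,j+\ell_m\leq k<j+\ell_{m+1}\},\\
G_{j,m}=\sum_{k\in I_{j,m}}D_k,\qquad e_{j,m}(f)^2=\sum_{k\in I_{j,m}}d_k(f)^2.
\end{gather*}
Then $Q_j=\sum_mG_{j,m}$. With $\alpha_m=a_{\ell_m}$, we have
\begin{equation}\label{blocks}
\sum_je_{j,m}(f)^2\leq2^m\|f\|^2,\qquad\sum_m2^m\alpha_m\lesssim1.
\end{equation}
The second inequality holds because $a_\ell$ is non increasing and summable.

\begin{lemma}\label{hh}
$\sum_j|\langle T_jQ_jf,Q_jg\rangle|\lesssim\|f\|\,\|g\|$.
\end{lemma}

\begin{proof}
By (a) and (b) of Lemma \ref{walk} and by \eqref{high},
$$|\langle T_jG_{j,n}f,G_{j,m}g\rangle|\lesssim\alpha_m\,e_{j,n}(f)\,e_{j,m}(g).$$
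Using $T_j^*$ instead, we get the same bound with $\alpha_n$ in place of $\alpha_m$. By \eqref{blocks}, the sum over $j$, $m$ and $n$ is at most a constant times
$$\sum_{m,n}\alpha_{\max(m,n)}\,2^{(m+n)/2}\,\|f\|\,\|g\|\lesssim\|f\|\,\|g\|.\qedhere$$
\end{proof}

\begin{lemma}\label{ll}
We have
$$\Bigl|\sum_j\langle T_jP_jf,P_jg\rangle-\sum_k\langle b_{k+1}P_kf,D_kg\rangle-\sum_k\langle b^*_{k+1}P_kg,D_kf\rangle\Bigr|\lesssim\|f\|\,\|g\|,$$
where all sums run from $k_0$ to $k_1$.
\end{lemma}

\begin{proof}
By telescoping, $\langle T_jP_jf,P_jg\rangle$ equals
$$\langle T_jP_{k_0}f,P_{k_0}g\rangle+\sum_{k_0\leq k<j}\Bigl(\langle T_jP_kf,D_kg\rangle+\langle T_j^*P_kg,D_kf\rangle+\langle T_jD_kf,D_kg\rangle\Bigr).$$
We replace $T_j$ and $T_j^*$ by the operators of multiplication by $\tau_j$ and $\tau_j^*$. By \eqref{low}, \eqref{sm} and Lemma \ref{walk}(a), the error in the first term is at most a constant times $2^{-(j-k_0)/2}\|f\|\,\|g\|$. The error in the term with index $k$ is at most a constant times
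$$2^{-(j-k)/2}\bigl(d_k(f)+d_{k+1}(f)\bigr)\,d_k(g).$$
These errors add up to $O(\|f\|\,\|g\|)$. Summing the remaining terms in $j$, we obtain the two sums over $k$ in the statement, plus
$$\langle b_{k_0}P_{k_0}f,P_{k_0}g\rangle+\sum_k\langle b_{k+1}D_kf,D_kg\rangle.$$
This is $O(\|f\|\,\|g\|)$ by \eqref{weighted} and the Cauchy-Schwarz inequality.
\end{proof}

By \eqref{split} and the last two lemmas,
\begin{equation}\label{reduced}
\sum_j\langle T_jf,g\rangle=\Pi(f,g)+\Pi^*(g,f)+O(\|f\|\,\|g\|),
\end{equation}
where
$$\Pi(f,g)=\sum_k\langle b_{k+1}P_kf,D_kg\rangle+\sum_j\langle T_jP_jf,Q_jg\rangle$$
and $\Pi^*$ is the analogous form for $T^*$.

\section{The paraproduct}\label{secpara}

We will compare $\Pi$ with a martingale paraproduct. Inside expectations, the functions $b_k$ and $\tau_j$ are evaluated at $X_\infty$ unless another point is indicated. We define
$$\Pi_0(f,g)=\sum_k\E[b_{k+1}f_k\,\Delta_kg]+\sum_j\E[\tau_jf_j\,(g_\infty-g_j)].$$

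\begin{lemma}\label{compare}
$|\Pi(f,g)-\Pi_0(f,g)|\lesssim\|f\|\,\|g\|$.
\end{lemma}

\begin{proof}
We first compare the sums over $k$. Put $u=P_kf$. By \eqref{dual}, the difference of the $k$th terms is $\E[b_{k+1}(u(X_\infty)-f_k)\Delta_kg]$. We write $u(X_\infty)-f_k=\sum_{i\geq k}\eta_i$, where
$$\eta_k=u(X_{k+1})-f_k,\qquad\eta_i=u(X_{i+1})-u(X_i)\quad\text{for }i>k.$$
By (c) and (d) of Lemma \ref{walk}, $\|\eta_i\|_\PP\lesssim2^{-(i-k)/2}d_k(f)$. Since $\eta_i\Delta_kg$ is $\FF_{i+1}$-measurable, \eqref{cond} gives
$$|\E[b_{k+1}\eta_i\,\Delta_kg]|\lesssim(1+i-k)\,2^{-(i-k)/2}\,d_k(f)\,d_k(g).$$
The sum over $i$ and $k$ is $O(\|f\|\,\|g\|)$.

Next we compare the sums over $j$. Now put $u=P_jf$ and, for $j\leq k\leq\infty$,
$$H_k=\int K_j(X_k,y)\,(u(y)-f_j)\,d\mu(y),\qquad V_k=\int J_j(X_k,y)\,|u(y)-f_j|\,d\mu(y).$$
By \eqref{dual}, the difference of the $j$th terms is
$$\E[H_\infty(g_\infty-g_j)]=\sum_m\E\bigl[H_\infty(g_{j+\ell_{m+1}}-g_{j+\ell_m})\bigr].$$
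By \eqref{sm} and Lemma \ref{walk}(d),
$$\|V_k\|_\PP\leq\EE_j(u)^{1/2}+\|u(X_k)-f_j\|_\PP\lesssim d_j(f).$$
For the term $m=0$ we use that $|H_\infty|\lesssim V_\infty$, by \eqref{k1}. For $m\geq1$ and $k=j+\ell_m$, we may subtract from $H_\infty$ the $\FF_k$-measurable variable $H_k$. By \eqref{k2} and \eqref{dist}, $|H_\infty-H_k|\lesssim\alpha_mV_k$. In both cases, the $m$th term is at most a constant times $\alpha_m\,d_j(f)\,e_{j,m}(g)$. By \eqref{blocks}, the sum over $j$ and $m$ is $O(\|f\|\,\|g\|)$.
\end{proof}

\begin{lemma}\label{para}
$|\Pi_0(f,g)|\lesssim\|f\|\,\|g\|$.
\end{lemma}

\begin{proof}
Since $b_{k_0}=b_{k+1}+\sum_{j\leq k}\tau_j$ and $g_\infty-g_j=\sum_{k\geq j}\Delta_kg$, we have
\begin{equation}\label{pi0}
\Pi_0(f,g)=\E\Bigl[b_{k_0}\sum_kf_k\,\Delta_kg\Bigr]-\sum_j\sum_m\E[\tau_jW_{j,m}],
\end{equation}
where $W_{j,m}=\sum_{k\in I_{j,m}}(f_k-f_j)\Delta_kg$.

For the first term, let $\gamma_k=\sum_{j<k}\tau_j(X_k)$, which is $\FF_k$-measurable. By \eqref{high},
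$$|b_{k_0}(X_\infty)-\gamma_k|\lesssim|b_{k+1}(X_\infty)|+1+\sum_{\ell\geq1}a_\ell.$$
Hence $\E[\,|b_{k_0}-\gamma_k|\;|\,\FF_{k+1}]\lesssim1$, by \eqref{cond}. From \eqref{feff} and Doob's inequality we infer that the first term of \eqref{pi0} is at most a constant times
$$\E\Bigl[\max_k|f_k|\,\Bigl(\sum_k|\Delta_kg|^2\Bigr)^{1/2}\Bigr]\lesssim\|f\|\,\|g\|.$$

For the second term, note that $\E[W_{j,m}\,|\,\FF_{j+\ell_m}]=0$. So we may replace $\tau_j(X_\infty)$ by $\tau_j(X_\infty)-\tau_j(X_{j+\ell_m})$, which is $O(\alpha_m)$ by \eqref{high}. By \eqref{davis} and Doob's inequality,
$$\E|W_{j,m}|\lesssim\Bigl\|\max_{j\leq k<j+\ell_{m+1}}|f_k-f_j|\Bigr\|_\PP\,e_{j,m}(g)\lesssim\Bigl(\sum_{j\leq k<j+\ell_{m+1}}d_k(f)^2\Bigr)^{1/2}e_{j,m}(g).$$
Thus $\sum_j|\E[\tau_jW_{j,m}]|\lesssim2^m\alpha_m\|f\|\,\|g\|$, and we sum in $m$ using \eqref{blocks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
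Lemmas \ref{compare} and \ref{para} apply both to $\Pi$ and to $\Pi^*$. So \eqref{reduced} implies \eqref{goal}. The bounded functions which vanish outside a ball are dense in $L^2(\mu)$, and the constants do not depend on $\ve$. The converse assertion was shown at the beginning of Section \ref{seckernel}.
\end{proof}

\section{Carleson measures for complete Pick spaces}\label{secpick}

We now prove Theorem \ref{carleson}. We identify $x\in\Omega$ with $\beta(x)$. Then $k$ is the restriction to $\Omega$ of the Drury-Arveson kernel $1/(1-(x,y))$ of the unit ball of $\ell^2$. We denote this kernel by $k$ too, and we write $k_y=k(\cdot,y)$.

For $F\subset\Omega$, set $F_\delta=\{y\in F:|y|\leq1-\delta\}$ and
$$I(F)=\int_F\int_F\re k\,d\mu\,d\mu.$$
If $g$ is real, bounded, and vanishes outside some $\Omega_\delta$, then
\begin{equation}\label{energy}
\Bigl\|\int g(y)\,k_y\,d\mu(y)\Bigr\|^2=\iint g(y)\,g(z)\re k(y,z)\,d\mu(y)\,d\mu(z).
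\end{equation}
The norm here may be taken either in $\HH$ or in $H^2_\infty$. By duality, it follows that $I(Q_\delta)\leq\|\mu\|_{\mathcal C}\,\mu(Q)$ for every box $Q$. Letting $\delta\to0$, we get $[\mu]\leq\|\mu\|_{\mathcal C}$. To prove the other inequality we may assume that $[\mu]=1$.

\begin{lemma}\label{growth}
For all $x\in\Omega$ and $r>0$, we have $\mu(Q(x,r))\leq16r$. In particular, $\mu(\{x\})\leq16(1-|x|^2)$.
\end{lemma}

\begin{proof}
Let $Q=Q(x,r)$ and $v=\int_{Q_\delta}k_y\,d\mu(y)\in H^2_\infty$. Since $\re k>0$, \eqref{energy} gives $\|v\|^2\leq\mu(Q)$.

Suppose that $r\leq1$ and let $w=(1-r)x$, so that $k(w,w)\leq1/r$. For $y\in Q$, the number $1-(w,y)=r+(1-r)(1-(x,y))$ has real part at least $r$ and modulus at most $2r$. Thus $\re k(w,y)\geq1/(4r)$, and
$$\frac{\mu(Q_\delta)}{4r}\leq|v(w)|\leq\Bigl(\frac{\mu(Q)}r\Bigr)^{1/2}.$$
If $r>1$, we use instead that $\mu(Q_\delta)=v(0)\leq\mu(Q)^{1/2}$. In both cases the first assertion follows by letting $\delta\to0$. The second holds because $x\in Q(x,r)$ for all $r>1-|x|^2$.
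\end{proof}

We define $d(x,y)=|1-(x,y)|^{1/2}$ for $x\neq y$, and $d(x,x)=0$. The triangle inequality is \cite[Proposition 5.1.2]{Rudin}, applied in the span of three points. So $d$ is a metric on $\Omega$, and its balls are $B(x,t)=Q(x,t^2)\cup\{x\}$. By Lemma \ref{growth},
$$\mu(B(x,t))\leq\lambda(x,t):=16\,(t^2+1-|x|^2).$$
For $x\neq y$ we have
\begin{equation}\label{depth}
1-|x|^2\leq2(1-|x|)\leq2d(x,y)^2,\qquad|x-y|^2\leq2d(x,y)^2.
\end{equation}
Hence \eqref{upper} holds with $C_0=4$, and $\lambda(x,d(x,y))\leq48\,d(x,y)^2$ for $x\neq y$.

\begin{lemma}
The function $K=\re k$ is a Calder\'on-Zygmund kernel, with $\omega(t)=t$ and an absolute constant $A$.
\end{lemma}

\begin{proof}
The kernel is symmetric and $|K(x,y)|\leq d(x,y)^{-2}$. Suppose that $0<d(x,x')\leq d(x,y)/2$. By \eqref{depth},
\begin{align*}
|(x-x',y)|&\leq|x-x'|\,|y-x|+(1-|x|^2)+|1-(x',x)|\\
&\leq2d(x,x')\,d(x,y)+3d(x,x')^2\leq4d(x,x')\,d(x,y).
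\end{align*}
Since $d(x',y)\geq d(x,y)/2$, we get
$$|k(x,y)-k(x',y)|=\frac{|(x-x',y)|}{d(x,y)^2\,d(x',y)^2}\leq16\,\frac{d(x,x')}{d(x,y)^3}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{carleson}]
Let $B=B(x,t)$ and $Q=Q(x,t^2)$. By \eqref{energy} and monotone convergence, the set function $I(\cdot)^{1/2}$ is subadditive. By Lemma \ref{growth}, $I(\{x\})\leq16\,\mu(\{x\})$. Therefore
$$\int_B|T_\ve\chi_B|\,d\mu\leq I(B)\leq\bigl(I(Q)^{1/2}+I(\{x\})^{1/2}\bigr)^2\leq25\,\mu(B).$$
So condition (a) of Theorem \ref{t1} holds with $\rho=4$ and an absolute constant, and the operators $T_\ve$ are bounded on $L^2(\mu)$ by an absolute constant. As $K>0$, monotone convergence gives the same bound for the operator with kernel $K\chi_{\{x\neq y\}}$. The diagonal contributes the operator of multiplication by $k(x,x)\mu(\{x\})\leq16$.

Hence the right side of \eqref{energy} is at most $C\|g\|_{L^2(\mu)}^2$. For $f\in\HH$ and $g$ as in \eqref{energy}, it follows that
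$$\Bigl|\int fg\,d\mu\Bigr|=\Bigl|\Bigl(f,\int g(y)\,k_y\,d\mu(y)\Bigr)_\HH\Bigr|\leq C^{1/2}\|f\|_\HH\,\|g\|_{L^2(\mu)}.$$
Taking the supremum over $g$, we bound the $L^2(\mu)$ norms of the real and imaginary parts of $f$. We conclude that $\|\mu\|_{\mathcal C}\leq2C$.
\end{proof}

\end{document}
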